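\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{mcor}[main]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\B}{\mathcal B}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\ot}{\mathbin{\overline{\otimes}}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\SL}{SL}
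\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}

\begin{document}

\title[W$^*$-rigidity for actions of lattices in $\SL_n(\R)$]{W$^*$-rigidity for arbitrary actions of lattices in $\SL_n(\R)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a lattice in $\SL_n(\R)$ or $\PSL_n(\R)$, $n\geq 3$. We prove that for every free ergodic probability measure preserving action $\Gamma\curvearrowright X$, the II$_1$ factor $L^\infty(X)\rtimes\Gamma$ has a unique group measure space Cartan subalgebra, up to unitary conjugacy. Consequently, every such action is virtually W$^*$-superrigid, unless it factors onto the quotient of $\PSL_n(\R)$ by a lattice. The main tool is a superrigidity theorem for commuting actions of $\PGL_n(\R)$ and $\SL_n(\R)$ on von Neumann algebras. This theorem also describes all embeddings between the group factors of lattices in $\PSL_n(\R)$, with no assumption on the index.
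\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and statement of results}
A basic problem in operator algebras is to decide how much of a free ergodic probability measure preserving (pmp) action $\Gamma\curvearrowright X$ is retained by the II$_1$ factor $L^\infty(X)\rtimes\Gamma$. By Singer's theorem \cite{Si55}, knowing the Cartan subalgebra $L^\infty(X)$ amounts to knowing the orbit equivalence relation. Subalgebras arising in this way are called {\it group measure space Cartan subalgebras}. If a factor has only one, up to unitary conjugacy, then the problem becomes one of ergodic theory.

Ozawa and Popa found the first factors with a unique Cartan subalgebra \cite{OP07}. Popa and Vaes then found groups all of whose actions give a unique group measure space Cartan subalgebra \cite{PV09}. They later proved uniqueness among all Cartan subalgebras for arbitrary actions of non-elementary hyperbolic groups \cite{PV11,PV12}. Very recently, Chifan obtained the group measure space statement for arbitrary actions of mapping class groups \cite{Ch26}.

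For higher rank lattices, orbit equivalence has long been understood through the work of Zimmer and Furman \cite{Zi84,Fu99}. In contrast, the uniqueness problem for their actions is a well-known open question (see \cite{Po13,Io17}). These groups have property (T) and are not weakly amenable, so the usual deformations are missing, and the available results concern special actions. Ioana proved W$^*$-superrigidity of Bernoulli actions \cite{Io10} (see also \cite{Ber26}). Boutonnet, Ioana and Peterson treated compact actions, with uniqueness among weakly compact Cartan subalgebras \cite{BIP18}.

Our first main result makes no assumption on the action.

\begin{main}\label{A}
Let $\Gamma$ be a lattice in $\SL_n(\R)$ or $\PSL_n(\R)$, $n\geq 3$. Let $\Gamma\curvearrowright X$ be any free ergodic pmp action and put $M=L^\infty(X)\rtimes\Gamma$. Assume that $M^t=L^\infty(Y)\rtimes\Lambda$, for some $t>0$ and a free ergodic pmp action of a countable group $\Lambda$.

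Then $L^\infty(Y)$ is unitarily conjugate to $L^\infty(X)^t$.
\end{main}

Two actions are {\it virtually conjugate} if they become conjugate after dividing by finite normal subgroups and passing to ergodic components of finite index subgroups.

\begin{mcor}\label{B}
In the setting of Theorem \ref{A}, the actions $\Gamma\curvearrowright X$ and $\Lambda\curvearrowright Y$ are stably orbit equivalent. They are virtually conjugate, provided that $\Gamma\curvearrowright X$ has no quotient $\Gamma\curvearrowright(\PSL_n(\R)/\Sigma,\mathrm{Haar})$ with $\Sigma$ a lattice.
\end{mcor}

\begin{remark}
The proviso cannot be dropped, because the translation actions of two lattices on each other's coset spaces are stably orbit equivalent. Theorem \ref{A} does not address Cartan subalgebras which do not come from free actions. Their uniqueness is not needed for Corollary \ref{B}, and we leave it open.
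\end{remark}

Theorem \ref{A} follows from a result on actions of Lie groups. Put $G_n=\PGL_n(\R)$ and $H_n=\SL_n(\R)$. For $n\geq3$, let $\widetilde G_n=G_n\rtimes\mathbb Z/2\mathbb Z$ be the automorphism group of $G_n$. We let $G_n$ and $H_n$ act on it by left and right translations, respectively.

\begin{definition}
A {\bf $(G,H)$-system} is a von Neumann algebra $\M$ with separable predual, endowed with commuting continuous actions of $G$ and $H$, such that
\begin{enumerate}
\item the action of $G$ is {\it integrable}, i.e.\ the operator valued weight $E_G(x)=\int_Gg(x)\,dg$ is semifinite, and
\item the fixed point algebra $\M^G$ carries an $H$-invariant faithful normal state $\phi$.
\end{enumerate}
\end{definition}

Our main technical result is the following.

\begin{main}\label{C}
Let $\M$ be a $(G_n,H_n)$-system, $n\geq 3$. Assume that no normal state on $\M$ is $H_n$-invariant.

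Then there is a $(G_n\times H_n)$-equivariant unital normal $*$-homomorphism $L^\infty(\widetilde G_n)\to\M$.
\end{main}

A cocycle $H_n\times X\to G_n$ over a pmp action makes $L^\infty(X\times G_n)$ a system. In this case Theorem \ref{C} is a form of Zimmer's cocycle superrigidity theorem \cite{Zi84}. Its conclusion is modeled on the notion of tautness from \cite{BFS10}. Systems are related to the von Neumann couplings of Ishan, Peterson and Ruth \cite{IPR19}, but finiteness is required on one side only. This is essential for Theorem \ref{A}, since the comultiplication used in its proof has infinite index.

The same feature gives an application to group factors. The recent preprint \cite{OAI26} describes the bimodules of {\it finite} index between the factor of a property (T) lattice and an arbitrary group factor. We do not use it here. For lattices in $\PSL_n(\R)$, we show that finiteness of the index is automatic. See \cite{PV21} for earlier results on embeddings of II$_1$ factors.

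\begin{mcor}\label{D}
Let $\Gamma,\Sigma<\PSL_n(\R)$ be lattices, $n\geq 3$, and let $\theta:L(\Sigma)\to L(\Gamma)^t$ be a unital normal $*$-homomorphism. Then $t\in\mathbb N$. Moreover, there are a finite index subgroup $\Sigma_0<\Sigma$, automorphisms $\alpha_1,\dots,\alpha_k\in\widetilde G_n$ with $\alpha_i(\Sigma_0)\subset\Gamma$, and finite dimensional unitary representations $\kappa_i$ of $\Sigma_0$ such that, up to unitary conjugacy,
$$\theta(u_\sigma)=\bigoplus_{i=1}^k\kappa_i(\sigma)\otimes u_{\alpha_i(\sigma)},\quad\text{for all }\sigma\in\Sigma_0.$$
Every unital endomorphism of $L(\Gamma)$ is an automorphism.
\end{mcor}

\subsection{Comments on the proofs}
We follow the strategy of Drimbe, Hoff and Ioana \cite{DHI16}. They use the ambient Lie group to reach rank one groups which the lattice does not contain as factors. They then apply the resulting information to the comultiplication $\Delta(bv_s)=bv_s\otimes v_s$ of \cite{PV09}. Here the ambient group is simple, and its Levi quotients replace the direct factors.

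Let $M=A\rtimes\Gamma=B\rtimes\Lambda$ and let $\Delta$ be the comultiplication of the second decomposition. Two copies of $\Gamma$ act on $M\ot\langle M,e_A\rangle$, one on the right and one through $\Delta$. We induce these actions and apply Theorem \ref{C}. This gives a finite trace projection which behaves like the Jones projection of $\Delta(A)\subset\Delta(M)$. Since $\Delta(B)$ commutes with the finite trace projection $1\otimes e_A$, we get that $B\prec_MA$.

To prove Theorem \ref{C}, we flow along a singular direction of $H_n$. In the limit we obtain an equivariant positive map from the functions on a flag variety into $\M$. Such boundary maps are familiar from \cite{BIP18,BH19}. The difficulty is to prove that the map is multiplicative and that its translates under $H_n$ commute. (A similar commutation problem arises for curve complexes in \cite{CFS26}.) Multiplicativity follows from a trace estimate which needs $n\geq3$. Commutation is proved by induction on $n$, using projective geometry. The induction starts from $(G_2,H_2)$-systems on which $G_2$ is ergodic. We treat these by analytic continuation in a family of compact operators.

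\subsection{Organization of the paper}
Section 2 contains preliminaries. Section 3 passes from a system to its Levi quotients. Sections 4 and 5 deal with rank one and higher rank. The results stated above are derived in Section 6.

\section{Preliminaries}

\subsection{Terminology}
Von Neumann algebras are non-zero and have separable predual. We denote by $U$ the canonical implementation of an action on $\cH=L^2(\M)$. We view $H_m$ as the upper left corner of $H_n$, for $m\leq n$. In Sections 2 and 3, $H=H_n$ with $n\geq 2$, and $G$ is a finite, possibly empty, product of groups $G_k$, $k\geq2$.

For a system $\M$, the weight $\varphi=\phi\circ E_G$ is faithful, normal, semifinite and $(G\times H)$-invariant. If it is a trace, we call $\M$ {\it tracial} and write $\varphi=\Tr$. For $x,y\geq0$, we then write $\Tr(xy)$ for $\Tr(y^{1/2}xy^{1/2})$.

By Moore's theorem \cite{Mo66}, a vector in a unitary representation of $H$ which is fixed by a closed non-compact subgroup $S$ is fixed by $H$. Hence $\M^{G\times S}=\M^{G\times H}$, and every $x\in\M^S$ with $\varphi(x^*x)<\infty$ is fixed by $H$.

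A {\it $G$-map} on a locally compact $G$-space $Z$ is a bounded positive equivariant map $\Psi:C_0(Z)\to\M$. We view it as an operator valued measure. Thus it can be restricted to invariant Borel sets and projected to quotients of $Z$. It is {\it unital} if its total mass is $1$, {\it sharp} if it is multiplicative, and {\it $S$-fixed} if its values are. We use the following elementary facts freely.
\begin{itemize}
\item A unital $G$-map is sharp iff $\Psi(f)\Psi(f')=0$ whenever $f,f'$ have disjoint compact supports.
\item If $\pi_1,\pi_2$ are sharp and unital, and $\pi_1(f)x\pi_2(f')=0$ for all such $f,f'$, then $\pi_1(f)x=x\pi_2(f)$ for all $f$.
\item A convex set of sharp $G$-maps has at most one element.
\item If there is a unital $G$-map on a proper $G$-space, then the action is integrable.
\end{itemize}

A sharp unital $G$-map on $G$ extends to a normal embedding of $L^\infty(G)$. The next lemma is a special case of Landstad duality.

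\begin{lemma}\label{landstad}
If $\mathcal D^G=\C$ and $L^\infty(G)\subset\mathcal D$ unitally and equivariantly, then $\mathcal D=L^\infty(G)$.
\end{lemma}

{\it Proof.} For $x\in\mathcal D$ and $f,f'\in C_c(G)$, the weak integral $\int g(fxf')\,dg$ is a scalar. Let $\psi,k,k'\in C_c(G)$. Approximate $\psi(g)k(y)$ uniformly by sums $\sum_ik_i(y)f_i(g^{-1}y)$, with all $k_i,f_i$ supported in one compact set. Take $f'=1$ on a large compact set. Then the elements $\sum_ik_i\big(\int g(f_ixf')\,dg\big)k'$ of $L^\infty(G)$ approximate $k\big(\int\psi(g)g(x)\,dg\big)k'$. Hence $x\in L^\infty(G)$. \hfill$\blacksquare$

\subsection{Induced algebras}\label{induced}
Let a closed subgroup $Q<G$ act on $\mathcal C_0$. Then $\mathcal C=\Ind_Q^G\mathcal C_0$ consists of the $c\in L^\infty(G,\mathcal C_0)$ with $c(gq)=q^{-1}(c(g))$, and $\mathcal C^G=\mathcal C_0^Q$. We call $\mathcal C_0$ the {\it fiber}.

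The values of a bounded equivariant map $\Psi:C_0(Z)\to\mathcal C$ are norm continuous functions on $G$. Evaluation at the identity is therefore a bijection onto the bounded $Q$-equivariant maps $\Psi_0:C_0(Z)\to\mathcal C_0$. Its inverse is given by $\Psi(f)(g)=\Psi_0(g^{-1}f)$. It preserves positivity, unitality and sharpness. If $Z$ fibers over $G/Q$ and a $G$-map $\Psi$ projects to the inclusion $C(G/Q)\subset\mathcal C$, then $\Psi_0$ is carried by the fiber of $Z$ over $eQ$.

By Takesaki's imprimitivity theorem \cite[Section X.4]{Ta03}, every action $G\curvearrowright\mathcal C$ with a sharp unital $G$-map $\Pi:C_0(G/Q)\to\mathcal Z(\mathcal C)$ is of this form. An action which commutes with $G$ and fixes $\Pi$ comes from an action on $\mathcal C_0$ which commutes with $Q$.

\subsection{The Satake compactification}\label{satake}
Let $P<G$ be the upper triangular subgroup. A standard parabolic subgroup $Q\supset P$ is block upper triangular. Let $\overline Q=Q/R$ be the product of the projective linear groups of its diagonal blocks. Let $\theta_Q$ be the set of simple roots which separate consecutive blocks.

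Let $\mathcal X$ be the symmetric space of $G$, with base point $o$, and $\overline{\mathcal X}$ its maximal Satake compactification. We recall the following from \cite{GJT98}. For a simple root $\alpha$, let $\alpha(go)$ be the logarithm of the corresponding ratio of consecutive singular values of $g$. It extends continuously to $\overline{\mathcal X}\to[0,\infty]$. The $G$-orbits in $\overline{\mathcal X}$ are the sets
$$Z_Q=\{x\mid\alpha(x)=\infty\text{ exactly for }\alpha\in\theta_Q\},$$
and $Z_G=\mathcal X$. Where all $\alpha\in\theta_Q$ are positive, the singular value decomposition defines a continuous map $x\mapsto x_Q\in G/Q$. On $Z_Q$ it is an equivariant fibration whose fiber is the symmetric space of $\overline Q$.

For fixed $k\in G$, the differences $\alpha(gko)-\alpha(go)$ are bounded. The distance between $(gko)_Q$ and $(go)_Q$ tends to $0$ as $\min_{\alpha\in\theta_Q}\alpha(go)\to\infty$.

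\section{From systems to their Levi quotients}

We introduce a condition which passes to Levi quotients and use it to locate limits at infinity.

\begin{definition}
A system is {\bf degenerate} if it admits a non-zero $H_2$-fixed $G$-map on $G/P$.
\end{definition}

If $G$ is trivial, then every system is degenerate. A {\it unit column} is a sequence $a=(a_j)$ in $\M$ with $\sum_jE_G(a_j^*a_j)=1$. Unit columns exist by integrability.

\subsection{Degenerate systems and invariant states}
The following lemma uses amenability of $G\curvearrowright G/P$, in the spirit of \cite{Zi84,Oz03}.

\begin{lemma}\label{state}
If $n\geq3$, then every degenerate $(G,H_n)$-system has an $H_n$-invariant normal state.
\end{lemma}

{\it Proof.} Let $\Psi$ witness degeneracy. Then $\Psi(1)\in\M^{G\times H}$. After multiplying $\Psi$ on both sides by a function of $\Psi(1)$ and passing to a corner, we may assume that $\Psi$ is unital. Stinespring's construction over $\M^{H_2}$ gives a linear map $f\mapsto c(f)$ into the columns over $\M^{H_2}$ with $c(f)^*c(f')=\Psi(\bar ff')$.

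Since $P$ is amenable, there are $m_i\in C_c(G/P\times G)$ with $\int|m_i(z,g)|^2dg=1$ and
$$\sup_z\int|m_i(kz,kg)-m_i(z,g)|^2\,dg\to0,\quad\text{for all }k\in G.$$
Put $f_{i,g}(z)=m_i(g^{-1}z,g^{-1})$. Define isometries $I_i:\cH\to L^2(G,\ell^2\otimes\cH)$ by $(I_i\xi)(g)=c(f_{i,g})U_g\xi$. They commute with $H_2$. They intertwine $y\in\M'$ with the operator $\tilde y:g\mapsto g(y)$. Also $\|I_iU_k-r_kI_i\|\to0$, where $r_k$ is right translation by $k\in G$.

For a unit column $a$, the isometry $\xi\mapsto(g\mapsto aU_g\xi)$ intertwines $y$ with $\tilde y$ and $U_k$ with $r_k$ exactly. Hence $\tilde y\mapsto y$, $r_k\mapsto U_k$ extends to a normal $*$-homomorphism $C\mapsto\overline C$ onto $\M'\vee U(G)=(\M^G)'$.

Choose a unit vector $\xi$ inducing $\phi$ on $\M^G$, and define normal states on $\M$ by $\omega_i(x)=\langle xI_i\xi,I_i\xi\rangle$. Let $h\in H_2$ and $\eps>0$. Since $U_h\xi$ also induces $\phi$, it is the image of $\xi$ under a partial isometry in $(\M^G)'$. By Kaplansky's theorem, some contraction $C$ in the $*$-algebra generated by the $\tilde y$ and $r_k$ satisfies $\|U_h\xi-\overline C\xi\|<\eps$. Then $\|U_hI_i\xi-CI_i\xi\|<\eps$ for large $i$. As $C$ commutes with $\M$, the functional of $CI_i\xi$ is dominated by $\omega_i$. Its mass is at least $(1-\eps)^2$. Thus $\|\omega_i\circ h-\omega_i\|\to0$.

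By the Powers--St{\o}rmer inequality, $\cH$ has almost invariant vectors for $H_2$, viewed as a discrete group. Consider $H_2\ltimes\R^2<H_n$. If $\R^2$ had no fixed vectors, the spectral measures of these vectors would yield an $H_2$-invariant probability measure on the projective line. There is none. By Moore's theorem, $H_n$ fixes a unit vector. \hfill$\blacksquare$

\subsection{Limits at infinity}
A unit column $a$ defines an isometry $V_a:\cH\to L^2(G,\ell^2\otimes\cH)$ by $(V_a\xi)(g)=g(a)\xi$. For $F\in L^\infty(G)$, put
$$\Phi_a(F)=V_a^*FV_a=\sum_j\int_GF(g)\,g(a_j^*a_j)\,dg.$$
Through $g\mapsto go$, this is a unital $G$-map on $\overline{\mathcal X}$. Fix $a$. Let $\mathcal S$ be a set of automorphisms of $\M$ which commute with $G$ and preserve $\phi$. For a mean $\mu$ on $\mathcal S$, put $\Phi^\mu=\int\beta\circ\Phi_a\,d\mu(\beta)$. This is again a unital $G$-map on $\overline{\mathcal X}$.

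The main example is the following. Let $d_t=\mathrm{diag}(e^t,\dots,e^t,e^{-(n-1)t})\in H$. Let $N$ be the unipotent radical of the stabilizer in $H$ of $W_0=\R^{n-1}\subset\R^n$. We let $\Phi_\infty$ be the limit of $d_t\circ\Phi_a$ along a free ultrafilter on $\mathbb N$.

\begin{lemma}\label{local}
If $h\in H$ commutes with $\mathcal S$, then $h$ fixes the projection of $\Phi^\mu|_{Z_Q}$ to $G/Q$, for every $Q$. Moreover, $\Phi_\infty$ is $N$-fixed.
\end{lemma}

{\it Proof.} Let $\mathcal R$ be the fixed point algebra of $\mathbb B(L^2(G)\otimes\ell^2)\ot\M$ under the diagonal action of $G$, where $G$ acts on $L^2(G)$ by left translation. It is generated by $\mathbb B(\ell^2)$, the right translations and the operators $g\mapsto g(x)$, $x\in\M$ \cite[Section X.1]{Ta03}. For a unit column $b$, the operator $C=V_bV_a^*$ belongs to $\mathcal R$, with $CV_a=V_b$ and $C^*V_b=V_a$.

Fix a normal state $\omega$. For $V\in\mathcal RV_a$ we have $V^*V\in\M^G$, and we put $\|V\|_\omega^2=\sup_{\beta\in\mathcal S}\omega(\beta(V^*V))$. Since $\phi$ is faithful and $\mathcal S$-invariant, on bounded sets $\phi(V^*V)\to0$ implies $\|V\|_\omega\to0$. So, given $\eps>0$, there is a contraction $C_0$ in the $*$-algebra of the above generators with
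$$\|V_b-C_0V_a\|_\omega<\eps\quad\text{and}\quad\|V_a-C_0^*V_b\|_\omega<\eps.$$
Let $|F_r|\leq1$ satisfy $\|F_r(\cdot\,k)-F_r\|_\infty\to0$ for all $k\in G$. Then $\|[F_r,C_0]\|\to0$. Comparing $V_b^*F_rV_b$, $V_b^*F_rC_0V_a$, $V_b^*C_0F_rV_a$ and $V_a^*F_rV_a$, we get
\begin{equation}\label{slow}
\sup_{\beta\in\mathcal S}\big|\omega\big(\beta(\Phi_b(F_r)-\Phi_a(F_r))\big)\big|\to0.
\end{equation}

Let $\chi:[0,\infty]\to[0,1]$ be continuous, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty]$. For $f\in C(G/Q)$ with $|f|\leq1$, take
$$F_r(x)=f(x_Q)\prod_{\alpha\in\theta_Q}\chi(\alpha(x)/r)\prod_{\alpha\notin\theta_Q}\big(1-\chi(\alpha(x)/r)\big).$$
By Section \ref{satake}, \eqref{slow} applies, and $F_r(x)\to f(x_Q)1_{Z_Q}(x)$ pointwise on $\overline{\mathcal X}$. Taking $b=h(a)$ proves the first assertion.

If $u\in N$, then $ud_t=d_tu_t$ with $u_t\to e$. The value of $\phi$ on $|V_{u_t(a)}-V_a|^2$ is $\sum_j\varphi(|u_t(a_j)-a_j|^2)$, which tends to $0$. Hence $\|V_{u_t(a)}-V_a\|_\omega\to0$, and the second assertion follows. \hfill$\blacksquare$

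\subsection{Reduction to smaller groups}

\begin{lemma}\label{levi}
Let $\Phi$ be a non-zero $G$-map on $Z_Q$ whose projection $\Psi$ to $G/Q$ is $H_m$-fixed, where $m\geq2$. If all $(\overline Q,H_m)$-systems are degenerate, then so is $\M$.
\end{lemma}

{\it Proof.} Let $\Psi=V^*\Pi(\cdot)V$ be the minimal Stinespring dilation. Its Hilbert space carries a normal representation of $\M'$ and a unitary representation of $G\times H_m$, both intertwined by $V$. Let $\mathcal C$ be the commutant of $\Pi$ and $\M'$. Then $G\times H_m$ acts on $\mathcal C$, and $\Pi$ is central and $H_m$-fixed.

By Arveson's Radon--Nikodym theorem \cite[Sections 1.3 and 1.4]{Ar69}, $c\mapsto V^*c\Pi(\cdot)V$ identifies the positive contractions of $\mathcal C$ with the positive maps $C(G/Q)\to\M$ dominated by $\Psi$. So the formula $V^*\widetilde\Phi(F)\Pi(f)V=\Phi(Ff)$ defines a unital $G$-map $\widetilde\Phi:C_0(Z_Q)\to\mathcal C$ which projects to $\Pi$.

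Let $\mathcal C_0$ be the fiber of $\mathcal C$ and put $\mathcal D=\mathcal C_0^R$. Then $\widetilde\Phi$ gives a unital $\overline Q$-map into $\mathcal D$ on the symmetric space of $\overline Q$. The state proportional to $\phi(V^*\cdot V)$ is faithful and $H_m$-invariant on $\mathcal D^{\overline Q}=\mathcal C^G$. Thus $\mathcal D$ is a $(\overline Q,H_m)$-system, and is degenerate. Inducing, we get a non-zero $H_2$-fixed $G$-map $C(G/P)\to\mathcal C$. Compressing it by $V$ finishes the proof. \hfill$\blacksquare$

\begin{lemma}\label{factor}
Let $G=G'\times G''$. Assume that a closed non-compact subgroup of $H$ fixes a non-zero positive $y\in\M^{G''}$ with $\phi(E_{G'}(y))<\infty$. If all $(G'',H)$-systems are degenerate, then so is $\M$.
\end{lemma}

{\it Proof.} By Moore's theorem, applied to the $(G',H)$-system $\M^{G''}$, the element $y$ is $H$-fixed. Cutting by a spectral projection of $E_{G'}(y)$, we may assume that $E_{G'}(y)$ is bounded. Let $e$ be the support of $y$. Then $e\M e$ is a $(G'',H)$-system, with state proportional to $\phi(E_{G'}(y^{1/2}\cdot y^{1/2}))$. Let $\Psi$ witness its degeneracy. Write $P=P'\times P''$. Then
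$$f\mapsto\int_{G'}g\big(y^{1/2}\,\Psi(f(gP',\cdot))\,y^{1/2}\big)\,dg$$
is a non-zero $H_2$-fixed $G$-map on $G/P$. \hfill$\blacksquare$

\begin{proposition}\label{small}
If $G=\prod_iG_{k_i}$ with all $k_i<n$, then every $(G,H_n)$-system is degenerate.
\end{proposition}

{\it Proof.} We use induction on $\dim G$, for all $n$ at once. We may assume that $G$ is non-trivial, so that $n\geq3$. Choose $Q$ with $\Phi_\infty(Z_Q)\neq0$.

If $Q$ contains a factor $G'$ of $G$, then $y=\Phi_\infty(f)$ is non-zero for some compactly supported $f\geq0$ on the symmetric space of $G'$. It is $N$-fixed, so Lemma \ref{factor} applies. Otherwise all blocks of $Q$ have size less than $n-1$. Since $H_{n-1}$ commutes with $d_t$, Lemmas \ref{local} and \ref{levi} apply with $m=n-1$. \hfill$\blacksquare$

\begin{corollary}\label{nondeg}
Let $\M$ be a non-degenerate $(G_n,H_n)$-system, $n\geq2$.
\begin{enumerate}
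\item If $x\in\M^N$ and $\varphi(x^*x)<\infty$, then $x=0$.
\item If a non-zero $G_n$-map on $Z_Q$ has $H_m$-fixed projection to $G_n/Q$, where $m\geq2$, then $Q$ has a block of size at least $m$.
\item If $\mathcal S$ is a group of automorphisms which commute with $G_n\times H_n$ and preserve $\phi$, then $\M^{\mathcal S}$ is a non-degenerate system.
\item The centralizer of $\varphi$ is a non-degenerate tracial system.
\end{enumerate}
\end{corollary}

{\it Proof.} Part (1) is Lemma \ref{factor} with $G''$ trivial. Part (2) follows from Lemma \ref{levi} and Proposition \ref{small}.

For (3), the maps $\Phi^\mu$ form a compact convex $\mathcal S$-invariant set. All of them are carried by $\mathcal X$, by Lemma \ref{local} and (2). Hence $\varphi(|\Phi^\mu(f)|^2)\leq\int|f(go)|^2dg$, for $f\in C_c(\mathcal X)$. Choose $f_j\in C_c(\mathcal X)$ with dense span such that these bounds are summable. Then $\Phi\mapsto(\Phi(f_j))_j$ identifies our set with a weakly compact convex subset of $\bigoplus_jL^2(\M,\varphi)$. Its element of minimal norm is $\mathcal S$-fixed. Thus $G_n$ acts integrably on $\M^{\mathcal S}$.

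Part (4) is (3) for the modular group of $\varphi$, which restricts on $\M^{G_n}$ to the modular group of $\phi$. \hfill$\blacksquare$

\section{Ergodic systems in rank one}

In this section $G=G_2$ and $H=H_2$. Our goal is to prove the following.

\begin{theorem}\label{rankone}
Let $\M$ be a non-degenerate $(G,H)$-system with $\M^G=\C$. Then $\M=L^\infty(G)$, and $H$ acts by right translations through a non-trivial homomorphism $H\to G$.
\end{theorem}

It suffices to find a sharp unital $G$-map on $G$. Indeed, Lemma \ref{landstad} then gives $\M=L^\infty(G)$. The automorphisms commuting with $G$ are right translations, and $H$ acts non-trivially by non-degeneracy. By Corollary \ref{nondeg}(4), we may thus assume that $\M$ is tracial. Note that $E_G(x)=\Tr(x)1$.

Let $K=\mathrm{SO}(2)<H$, $\B=\M^K$ and $\B_2=\B\cap L^2(\M)$. Write $N=\{n_u\}_{u\in\R}$ and $S=\{d_tn_u\}_{t,u\in\R}$. We view $G$ as the isometry group of the Poincar\'e disc $(\mathbb D,d)$, so that $G/P=\partial\mathbb D$. The function
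$$J_g(w)=e^{d(g0,w)-d(0,w)}=\frac{(|1-\bar bw|+|w-b|)^2}{(1-|b|^2)(1+|w|)^2},\qquad b=g0,$$
is positive and Lipschitz on $\overline{\mathbb D}$, and $J_{gg'}=J_g\cdot g(J_{g'})$.

Since $S$ is amenable, there are $S$-fixed unital $G$-maps on $\partial\mathbb D$. Let $\pi$ be any of them, and put $U^z_g=\pi(J_g^z)U_g$ for $z\in\C$.

\subsection{A family of compact operators}
Let $R_b$ denote right multiplication by $b$, and let $U(\psi)=\int\psi(g)U_g\,dg$. The next lemma is an analogue of the multiplicity bound of \cite{HLS81}.

\begin{lemma}\label{HS}
If $\psi\in C_c(G)$ and $b\in\B_2$, then $U(\psi)\cH\subset\M$ and $R_bU(\psi)$ is Hilbert--Schmidt.
\end{lemma}

{\it Proof.} Let $(x_i)$ be a finite orthonormal family in $\M\cap\cH$. By traciality, $E_G(x_ix_j^*)=\delta_{ij}$. So $(\xi_i)\mapsto(g\mapsto\sum_ig(x_i^*)\xi_i)$ is an isometry into $L^2(G,\cH)$. Pairing with $\psi$ gives $\sum_i|U(\psi)x_i|^2\leq\|\psi\|_2^2$. Both assertions follow. \hfill$\blacksquare$

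Let $\mathcal A$ be the free non-unital algebra on the symbols $[b,\psi,b']$, with $b,b'\in\B_2$ and $\psi\in C_c(G)$. Give it the involution $[b,\psi,b']^*=[b'^*,\psi^*,b^*]$. Define homomorphisms $\sigma_z$ on $\mathcal A$ by
$$\sigma_z([b,\psi,b'])=R_b\Big(\int\psi(g)U_g^z\,dg\Big)R_{b'}.$$
Approximating $\psi(g)J_g^z(x)$ by sums of products and using Lemma \ref{HS}, we see that $\sigma_z(x)$ is compact. It depends holomorphically on $z$. The map $\sigma_0$ is a $*$-representation with non-zero restriction to the invariant subspace $L^2(\B)$.

\begin{lemma}\label{eigen}
Let $x\in\mathcal A$ and let $\lambda\neq0$ be an eigenvalue of $\sigma_0(x)$ on $L^2(\B)$. Then for every small $\eps>0$ there is $\eta\neq0$ with $\sigma_\eps(x)\eta=\lambda\eta$ and $\pi(f)\pi(f')\eta=\pi(ff')\eta$, for all $f,f'$.
\end{lemma}

{\it Proof.} Recall that the positive definite spherical functions of $H$ are
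$$\Xi_r(h)=\int_K|hke_1|^{-r}dk,\qquad r\in[0,1]\cup(1+i\R).$$
They decrease in $r\in[0,1]$, and $|\Xi_{1+is}|\leq\Xi_1$. For $r\in[0,1)$ we have $\|h\|^{-r}\leq\Xi_r(h)\leq C_r\|h\|^{-r}$. Every continuous $K$-bi-invariant positive definite function is an integral of these functions against a positive measure.

The representation of $H$ on $\cH$ has no almost invariant vectors. Otherwise, we could choose such unit vectors $a_i$ in $\M\cap\cH$. A limit of the maps $\Phi_{a_i}$, restricted to $C(G/P)$, would then be $H$-fixed. Hence there is $r\in(0,1)$ with $|\langle U_h\xi,\xi\rangle|\leq\Xi_r(h)\|\xi\|^2$ for all $\xi\in L^2(\B)$. Put $h_{t,u}=d_tn_u$, for $t\in\mathbb N$ and $u\in[0,1]$.

\vskip 0.05in
{\bf Claim 1.} If $c\in\M\cap\cH$ and $\xi\in\B_2$, then $\int_0^1\|h_{t,u}(c)\xi\|_2^2\,du\leq Ce^{-rt}\|c^*c\|_2\|\xi\xi^*\|_2$.

{\it Proof of Claim 1.} Put $v=\xi\xi^*$. The integral equals $\langle c^*c,\int_0^1h_{t,u}^{-1}(v)\,du\rangle$. The second vector has squared norm $\iint\langle n_{e^{2t}(u-u')}(v),v\rangle\,du\,du'\leq C^2e^{-2rt}\|v\|_2^2$. \hfill$\square$

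\vskip 0.05in
Let $\zeta\in L^2(\B)$ be a unit eigenvector for $\lambda$. By Lemma \ref{HS}, $\zeta\in\B_2$. Put $y=\zeta\zeta^*$ and $p_\eps(g)=e^{-\eps d(0,g0)}$. For $f\in C(\overline{\mathbb D})$, let
$$T(f)=\int_Gf(g0)\,p_\eps(g)\,g(y)\,dg\quad\text{and}\quad T=T(1).$$

{\bf Claim 2.} $\|\pi(f')T(f)-T(f'f)\|_2\leq C_\eps\|f\|_\infty\mathrm{Lip}(f')$.

{\it Proof of Claim 2.} Let $\nu=\langle\pi(\cdot)\zeta,\zeta\rangle$. Since $\int g(\zeta\zeta^*)\,dg=1$, the square of the left side is at most
\begin{multline*}
\|f\|_\infty^2\int p_\eps(g)^2\,\|(\pi(f')-f'(g0))g(\zeta)\|_2^2\,dg\\
\leq\|f\|_\infty^2\mathrm{Lip}(f')^2\iint p_\eps(g)^2|gw-g0|^2\,d\nu(w)\,dg.
\end{multline*}
The average of $|gkw-g0|^2$ over the rotations $k$ is $1-|g0|^2$. So the last integral is a multiple of $\int_{\mathbb D}e^{-2\eps d(0,w)}(1-|w|^2)^{-1}$, taken with respect to Lebesgue measure. This is finite. \hfill$\square$

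\vskip 0.05in
{\bf Claim 3.} For small $\eps$ there is $c>0$ with $\|h_{t,u}(T)\zeta\|_2\geq ce^{-rt/4}$, for all large $t$ and all $u\in[0,1]$.

{\it Proof of Claim 3.} The function $q(h)=\langle h(T)\zeta,\zeta\rangle$ is $K$-bi-invariant and takes values in $[0,1]$. It tends to $1$ pointwise as $\eps\to0$. Let us check that it is positive definite.

By \cite{FH74}, $p_\eps(g)=\langle\kappa(g)v,v\rangle$ for a unitary representation $\kappa$. Let $Y=\sum_ic_ih_i(y)$. The operator $D=\int g(Y)\otimes\kappa(g)v\,dg$ is bounded, because each $h_i(\zeta^*)$ is a unit column. Put $Y_1=\int p_\eps(g)g(Y)\,dg$. Then
$$0\leq D^*D=E_G(Y^*Y_1)=\Tr(Y^*Y_1)=\sum_{i,j}c_i\bar c_j\,q(h_j^{-1}h_i).$$

If the measure representing $q$ vanished on $[0,r/4]$, then $q\leq\Xi_{r/4}$. This fails for small $\eps$. Hence $q(h)\geq c'\|h\|^{-r/4}-\Xi_1(h)$, with $c'>0$. As $\Xi_1\leq\Xi_r$ and $\|h_{t,u}\|$ is comparable to $e^t$, the claim follows. \hfill$\square$

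\vskip 0.05in
Since $g(T)=T(J_g^{-\eps})$, Claim 2 shows that $c_g=\pi(J_g^\eps)g(T)-T$ is bounded in $\M$ and in $\cH$, locally uniformly in $g$. For $h\in S$ we have $U_g^\eps h(T)-h(T)U_g=h(c_g)U_g$. Also, $h(T)$ commutes with every $R_b$. By telescoping, $(\sigma_\eps(x)-\lambda)h(T)\zeta$ is a finite sum of terms $D\int\psi(g)h(c_g)U_g\xi\,dg$. Here the bounded operator $D$, the function $\psi$ and the vector $\xi\in\B_2$ do not depend on $h$.

Put $\eta_{t,u}=h_{t,u}(T)\zeta$. Claim 1 gives
$$\int_0^1\|(\sigma_\eps(x)-\lambda)\eta_{t,u}\|_2^2\,du=O(e^{-rt}).$$
By Claims 1 and 2, the same estimate holds for $(\pi(f)\pi(f')-\pi(ff'))\eta_{t,u}$, with $f,f'$ in a countable dense set of Lipschitz functions. So for almost every $u$, all these vectors are $o(e^{-rt/4})$. Fix such a $u$. By Claim 3 and compactness of $\sigma_\eps(x)$, a subsequence of $\eta_{t,u}/\|\eta_{t,u}\|_2$ converges in norm. Its limit is the required $\eta$. \hfill$\blacksquare$

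\begin{corollary}\label{unique}
The map $\pi$ is sharp, and it is the only $S$-fixed unital $G$-map on $\partial\mathbb D$.
\end{corollary}

{\it Proof.} The projection onto the common kernel of all $\pi(f)\pi(f')-\pi(ff')$ lies in $\M^G$. It is non-zero by Lemma \ref{eigen}, so it equals $1$. Thus every member of the convex set of $S$-fixed unital $G$-maps is sharp. \hfill$\blacksquare$

\subsection{Trivializing the Busemann cocycle}

\begin{lemma}\label{lift}
For every $s\in\R$ there is a unitary $w_s\in\M$ which commutes with $\pi$ and satisfies $\pi(J_g^{is})g(w_s)=w_s$, for all $g\in G$.
\end{lemma}

{\it Proof.} Let $x$ and $\lambda$ be as in Lemma \ref{eigen}. By the analytic Fredholm theorem, the set of $z$ for which $\lambda$ is an eigenvalue of $\sigma_z(x)$ is discrete or equal to $\C$. So it equals $\C$.

As $\pi$ is sharp, $U^{is}$ is a unitary representation and $\sigma_{is}$ is a $*$-representation. Applying the above to $x^*x$ gives $\|\sigma_0(x)|_{L^2(\B)}\|\leq\|\sigma_{is}(x)\|$. Every non-zero representation of a C$^*$-algebra of compact operators has a non-zero intertwiner into the identity representation. Let $D:L^2(\B)\to\cH$ be a non-zero intertwiner from $\sigma_0$ to $\sigma_{is}$. Taking strong limits, we see that $D$ is right $\B$-modular and $DU_g=U_g^{is}D$. As $D^*D\in\B^G=\C$, we may assume that $D$ is isometric. Then
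$$\int_Kk\big((Db)^*(Db')\big)\,dk=b^*b',\quad\text{for all }b,b'\in\B_2.$$

Hence $\widetilde D(bx)(k)=k(Db)x$, for $b\in\B_2$ and $x\in\M$, defines a right $\M$-modular isometry $\cH\to L^2(K,\cH)$. It intertwines $U_g$ with the operator $k\mapsto k(\pi(J_g^{is}))U_g$. So for $F\in L^\infty(K)$ we have $\widetilde D^*F\widetilde D\in\M^G=\C$. Testing on $b\in\B_2$ shows that this scalar is $\int F$. The continuous function $k\mapsto\langle k(Db)x,k(Db')x'\rangle$ is therefore constant. Thus $bx\mapsto(Db)x$ extends to an isometry, which belongs to
$$\mathcal E=\{w\in\M\mid\pi(J_g^{is})g(w)=w,\text{ for all }g\in G\}.$$

This is a Hilbert space for the inner product $w'^*w\in\M^G$. If $\zeta$ is a unit eigenvector as in Lemma \ref{eigen}, then $w\mapsto w\zeta$ embeds $\mathcal E$ isometrically into $\ker(\sigma_{is}(x)-\lambda)$. So $\mathcal E$ is finite dimensional, and the connected solvable group $S$ has a unit eigenvector $w_s\in\mathcal E$. Then $w_s^*\pi(\cdot)w_s$ is an $S$-fixed unital $G$-map, hence equals $\pi$. It follows that $w_s$ commutes with $\pi$. Finally, $w_sw_s^*$ is then $G$-fixed, so $w_s$ is unitary. \hfill$\blacksquare$

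\subsection{Proof of Theorem \ref{rankone}}
We first show that $\pi$ is central. Let $G^\circ=\PSL_2(\R)$. The algebra $\M^{G^\circ}$ has dimension at most two, so $H$ fixes it. It is spanned by unitaries $v$ with $g(v)=\pm v$. By Corollary \ref{unique}, $v\pi(\cdot)v^*=\pi$. Thus $\M^{G^\circ}$ commutes with $\pi$.

Let $c\in\M$ with $\|c\|_1<\infty$. Then $\pi(J_g^{is})g(c)=w_s\,g(w_s^*c)$. The integral of this function over $G^\circ$ lies in $w_s\M^{G^\circ}$, so it commutes with $\pi$. Its coefficients at unit vectors have $L^1$-norm at most $\|c\|_1$. We may therefore integrate in $s$, and obtain
\begin{equation}\label{radon}
\int_{G^\circ}\pi\big(k\,\chi(\log J_g)\big)\,g(c)\,\pi(k')\,dg=0,
\end{equation}
for $\chi\in C_c^\infty(\R)$ and $k,k'\in C(\partial\mathbb D)$ with disjoint supports.

Left and right multiplication by $\pi$ define a representation $\Pi$ of $C(\partial\mathbb D\times\partial\mathbb D)$ on $\cH$. Let $O$ be the complement of the diagonal. For $F\in C_c(G^\circ\times O)$, put $I(F)=\int_{G^\circ}\Pi(F(g,\cdot))U_gc\,dg$. Apply \eqref{radon} to $\pi(f)c\pi(f')$, where $f,f'$ also have disjoint supports. This shows that $I$ vanishes on the functions
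$$F(g,x,x')=k(x)k'(x')\,f(g^{-1}x)f'(g^{-1}x')\,\chi(\log J_g(x)).$$
For $x\neq x'$, an element $g\in G^\circ$ is determined by $g^{-1}x$, $g^{-1}x'$ and $J_g(x)$, and depends continuously on these data. So the functions $F$ have compact support. They span a $*$-algebra which separates points and vanishes nowhere. By Stone--Weierstrass, $I=0$; supports are controlled by multiplying with a fixed member of this algebra. Hence $\Pi(C_c(O))c=0$, so $c$ commutes with $\pi$. Thus $\pi$ is central.

By uniqueness, the normalizer of $S$ fixes $\pi$. So the $H$-translates $\pi_p$ of $\pi$ are indexed by the projective line. Being central, they are given by measurable maps from the spectrum of $\mathcal Z(\M)$ to $\partial\mathbb D$. The set where two of these maps agree is $G$-invariant, hence null or conull. If it were conull for some $p\neq p'$, then double transitivity would make $\pi$ fixed by $H$, contrary to non-degeneracy.

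Three of the $\pi_p$ therefore define a sharp unital $G$-map on the space of distinct triples in $\partial\mathbb D$. Since $G$ acts simply transitively on this space, we are done. \hfill$\blacksquare$

\section{Ergodic systems in higher rank}

From now on, $G=G_n$ and $H=H_n$. The main result of this section is the following.

\begin{theorem}\label{ergodic}
Let $\M$ be a non-degenerate $(G,H)$-system with $n\geq3$ and $\M^{G\times H}=\C$. Then there are a non-trivial continuous homomorphism $\rho:H\to G$ and a sharp unital $G$-map $\Theta$ on $G$ such that $h(\Theta(F))=\Theta(F(\cdot\,\rho(h)))$, for all $h\in H$.
\end{theorem}

\subsection{Outline of the proof}
We argue by induction on $n$. By Corollary \ref{nondeg}(4), we may assume that $\M$ is tracial. There are five steps.

\begin{description}
\item[Step 1] The limit $\Phi_\infty$ gives a sharp $G$-map on the space of hyperplanes.
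\item[Step 2] For each hyperplane $W\subset\R^n$, there is a sharp $G$-map $\Theta_W$ on the space of projective embeddings $\PP(W)\to\PP(\R^n)$.
\item[Step 3] Two such embeddings agree on $\PP(W_1\cap W_2)$, where their images differ.
\item[Step 4] Evaluating $\Theta_W$ at $v\in\PP(W)$ gives a $G$-map which does not depend on $W$.
\item[Step 5] The maps $\Theta_W$ commute and glue to the required $\Theta$.
\end{description}

\subsection{Step 1}
By Lemma \ref{local} and Corollary \ref{nondeg}(1),(2), $\Phi_\infty$ is carried by the two orbits with block sizes $(n-1,1)$ and $(1,n-1)$. Their masses lie in $\M^{G\times N}=\C$. After twisting the action of $G$ by the inverse transpose, we may assume that the first orbit $Z=Z_Q$ has mass $c>0$. Here $Q$ is the stabilizer of $W_0$, and $G/Q$ is the space of hyperplanes.

Put $\Phi=c^{-1}\Phi_\infty|_Z$ and let $\pi$ be its projection to $G/Q$. By Lemma \ref{local}, $\pi$ is fixed by the stabilizer $Q'$ of $W_0$ in $H$. By Corollary \ref{nondeg}(2), it is not fixed by $H$.

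The open subset $\mathcal X\cup Z$ of $\overline{\mathcal X}$ consists of the positive semidefinite matrices of rank at least $n-1$, modulo scalars. The action is $g\cdot y=gyg^T$. Let
$$\Omega=\{(y,z)\in(\mathcal X\cup Z)\times Z\mid\im y\neq\im z\}.$$
For $(y,z)\in\Omega$, write $\det(y+\lambda z)=\sum_jc_j\lambda^j$. Simultaneous diagonalization shows that $c_j>0$ for $1\leq j\leq n-1$. Since $n\geq3$, the formula $(y,z)\mapsto y+(c_1/c_2)z$ defines a continuous equivariant map $\Omega\to\mathcal X$. Thus $G$ acts properly on $\Omega$, and there is a continuous $\beta\geq0$ on $\Omega$ with $\int_G\beta(g\omega)\,dg=1$ for all $\omega$.

\begin{lemma}\label{trace}
Let $\Psi$ be a unital $G$-map on $Z$. There is a Radon measure $m$ on $\Omega\cap(Z\times Z)$ such that $\int\beta\,dm\leq c^{-1}$ and
$$\Tr(\Phi(f_1)\Psi(f_2))=\int f_1\otimes f_2\,dm,$$
whenever $f_1,f_2\in C_c(Z)_+$ and $f_1\otimes f_2$ is supported in $\Omega$.
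\end{lemma}

{\it Proof.} The formula $\nu_t(f)=\sum_j\Tr(d_t(a_j^*a_j)\Psi(f))$ defines a probability measure on $Z$. For $F,f\geq0$ we have
$$\Tr\big(d_t(\Phi_a(F))\Psi(f)\big)=\int_G\int_ZF(go)f(gz)\,d\nu_t(z)\,dg.$$
The right side defines a measure $m_t$ on $\Omega$ with $\int\beta\,dm_t=1$. By properness, the $m_t$ are uniformly bounded on compact sets. Their ultralimit $m_\infty$ satisfies $\int\beta\,dm_\infty\leq1$. Lower semicontinuity of the trace gives $\Tr(\Phi_\infty(F)\Psi(f))\leq m_\infty(F\otimes f)$, when $F\otimes f\in C_c(\Omega)$. A positive bimeasure dominated by a Radon measure is a measure, and the lemma follows. \hfill$\blacksquare$

Take $\Psi=\Phi$. For $f_1,f_2$ as in the lemma, $\Phi(f_1)\Phi(f_2)$ is square integrable and $N$-fixed. It vanishes by Corollary \ref{nondeg}(1). Hence $\pi$ is sharp, and so it commutes with $\Phi$.

\subsection{Step 2}
Let $\mathcal C_0$ be the fiber of the relative commutant of $\pi$ in $\M^N$, and put $\mathcal D=\mathcal C_0^R$. It carries commuting actions of $\overline Q=G_{n-1}$ and $Q'$. The first action is integrable, because of $\Phi$. It is ergodic, since $\M^{G\times N}=\C$. By Section \ref{induced}, degeneracy of $\mathcal D$ would imply that of $\M$. Thus $\mathcal D$ is a non-degenerate $(G_{n-1},H_{n-1})$-system.

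Apply Theorem \ref{rankone} if $n=3$, and the induction hypothesis with Lemma \ref{landstad} if $n\geq4$. We get $\mathcal D=L^\infty(G_{n-1})$. The group $Q'$ acts by right translations, through a homomorphism which is trivial on $N$ and non-trivial on $H_{n-1}$. After a conjugation, its restriction to $H_{n-1}$ is the standard representation or its dual. The image of the normal subgroup $H_{n-1}N$ has trivial centralizer. So the homomorphism is the natural action of $Q'$ on $\PP(W_0)$ or on $\PP(W_0^*)$. For $n=3$ these actions are equivalent, and we choose the first. For a hyperplane $W$, write $W^\sharp$ for $W$ or $W^*$, accordingly.

Let $\mathcal F_W$ be the space of injective linear maps $W^\sharp\to\R^n$, modulo scalars. Then $\mathcal F_{W_0}=G/R$. Inducing the identification $\mathcal D=L^\infty(G_{n-1})$ gives a sharp unital $G$-map $\Theta_{W_0}$ on $\mathcal F_{W_0}$, which is $Q'$-equivariant. Translating by $H$, we obtain sharp unital $G$-maps $\Theta_W$ on $\mathcal F_W$ with
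\begin{equation}\label{natural}
h(\Theta_W(F))=\Theta_{hW}\big(A\mapsto F(Ah)\big),\quad\text{for all }h\in H.
\end{equation}
Here $h$ also denotes the induced map $W^\sharp\to(hW)^\sharp$.

Let $\pi_W$ be the projection of $\Theta_W$ under $A\mapsto\im A$. Then $\pi_{W_0}=\pi$. If $W_1\neq W_2$, then $\pi_{W_1}\neq\pi_{W_2}$, since the two stabilizers generate $H$.

Finally, by Section \ref{induced}, a unital $G_{n-1}$-map into $L^\infty(G_{n-1})$ is given by a probability measure. So there is a probability measure $\mu$ on the symmetric space of $G_{n-1}$ with
\begin{equation}\label{average}
\Phi(f)=\Theta_{W_0}\Big(A\mapsto\int f(AxA^T)\,d\mu(x)\Big).
\end{equation}

\subsection{Step 3}
Fix distinct hyperplanes $W_1,W_2$ and put $Y=W_1\cap W_2$. Write $\Theta_i=\Theta_{W_i}$ and $\pi_i=\pi_{W_i}$. Let $\Omega'$ be the set of pairs $(A_1,A_2)\in\mathcal F_{W_1}\times\mathcal F_{W_2}$ with distinct images.

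\begin{lemma}\label{agree}
We have $W^\sharp=W$. The formula $m'(F_1\otimes F_2)=\Tr(\Theta_1(F_1)\Theta_2(F_2))$ defines a Radon measure on $\Omega'$. For $m'$-almost every pair, $A_1$ and $A_2$ agree on $\PP(Y)$.
\end{lemma}

{\it Proof.} We may assume that $W_1=W_0$. Choose an inner product on $W_2^\sharp$. Apply Lemma \ref{trace} to the projection $\Psi$ of $\Theta_2$ under $A\mapsto AA^T$. By \eqref{average}, for $F_1\in C_c(\mathcal F_{W_1})_+$ we have $\Theta_1(F_1)\leq\Phi(f_1)$, for some $f_1\in C_c(Z)_+$ supported over an arbitrarily small neighborhood of the same hyperplanes. So $m'$ is a Radon measure. Also by \eqref{average}, the function
$$\beta'(A_1,A_2)=\int\beta(A_1xA_1^T,A_2A_2^T)\,d\mu(x)$$
satisfies $\int\beta'\,dm'\leq c^{-1}$. Its integral along every $G$-orbit is $1$.

The measure $m'$ is non-zero, because $\pi_1\neq\pi_2$. It is invariant under $G$ and under the common stabilizer $S<H$ of $W_1$ and $W_2$. As $G$ is unimodular, the restriction of $\beta'm'$ to the $G$-invariant Borel sets is the same for all functions with orbit integrals $1$. This restriction is thus a non-zero finite $S$-invariant measure.

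By Poincar\'e recurrence, a finite measure on a projective space which is invariant under a unipotent map is carried by its fixed points. Apply this to the $G$-invariant map $(A_1,A_2)\mapsto A_1^{-1}(\im A_2)$. Almost surely, this hyperplane of $W_1^\sharp$ is fixed by all unipotent maps of $W_1$ which preserve $Y$.

If $W^\sharp=W^*$, then $n\geq4$ and we get a fixed line in $W_1$. There is none, as $\dim Y\geq2$. So $W^\sharp=W$, and the hyperplane is $Y$. By symmetry, $A_1Y=A_2Y$ almost surely. Now apply recurrence to $A_2^{-1}A_1|_Y\in\PP(\mathrm{End}\,Y)$. This element is fixed under conjugation by all unipotent maps of $Y$, so it is scalar. \hfill$\blacksquare$

\subsection{Step 4}
For $v\in\PP(W)$, let $\pi_v^W$ be the projection of $\Theta_W$ to $\PP(\R^n)$ under $A\mapsto Av$.

\begin{lemma}\label{point}
If $v\in\PP(Y)$, then $\pi_v^{W_1}=\pi_v^{W_2}$.
\end{lemma}

{\it Proof.} Put $T(k)=\pi_v^{W_1}(k)-\pi_v^{W_2}(k)$. If $F_1\otimes F_2\in C_c(\Omega')$, then Lemma \ref{agree} gives
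$$\|\Theta_1(F_1)T(k)\Theta_2(F_2)\|_2^2=\int|F_1\otimes F_2|^2\,|k(A_1v)-k(A_2v)|^2\,dm'=0.$$
Hence $\pi_1(f)T(k)=T(k)\pi_2(f)$, for all $f\in C(G/Q)$.

Let $N_1<H$ be the group of unipotent elements which fix $W_1$ pointwise and preserve $W_2$. It is isomorphic to $Y$, hence non-compact. By \eqref{natural}, it fixes $\Theta_1$, $\pi_2$ and $T$. Let $\mathcal C_1$ be the fiber of the relative commutant of $\pi_1\oplus\pi_2$ in $\mathbb M_2(\M^{N_1})$. Let $\mathcal E$ and $\mathcal I$ be the upper left and upper right corners of $\mathcal C_1^R$.

Since $\M^{G\times N_1}=\C$, the map $\Theta_1$ and Lemma \ref{landstad} give $\mathcal E=L^\infty(\overline Q)$. A $\overline Q$-fixed element of $\mathcal I$ is a scalar intertwining $\pi_1$ and $\pi_2$, so it is zero.

\vskip 0.05in
{\bf Claim.} $\mathcal I=0$.

{\it Proof of the claim.} Let $x\in\mathcal I$ and $f\in C_c(\overline Q)$. For a compact set $C\subset\overline Q$, put $x_C=\int_{\overline Q}1_C\,l(f)\,l(x)\,dl$. Since $\mathcal I\mathcal I^*\subset\mathcal E$ and $\mathcal E$ is abelian, $\|x_C\|\leq\|f\|_1\|x\|$. As $C$ increases, $x_C$ converges to a $\overline Q$-fixed element of $\mathcal I$, whose cut by $1_C$ is $x_C$. Thus all $x_C$ vanish.

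Multiplying by $x^*$, we get $\int f(l^{-1}y)\,[l(x)x^*](y)\,dl=0$ for almost every $y\in\overline Q$. As $f$ is arbitrary, $l(x)x^*=0$ for almost every $l$. By continuity, $xx^*=0$. \hfill$\square$

\vskip 0.05in
Place $T(k)$ in the upper right corner and let $T_0(k)\in\mathcal C_1$ be its value at the identity. Assume that $k$ vanishes near $\PP(W_0)$. Choose $f\in C(G/Q)$ with $f(W_0)=1$, supported on hyperplanes which miss the support of $k$. Then $\pi_1(f^2)T(k)=\pi_1(f)T(k)\pi_2(f)=0$, so $T_0(k)=0$.

Therefore $T_0(k)$ depends only on the restriction of $k$ to $\PP(W_0)$. Since $R$ acts trivially on this set, $T_0(k)\in\mathcal I=0$ for all $k$. By equivariance, $T=0$. \hfill$\blacksquare$

\subsection{Step 5: end of the proof of Theorem \ref{ergodic}}
Write $\pi_v=\pi_v^W$. Since $n\geq3$, any two points of $\PP(\R^n)$ lie in a common hyperplane. So all the $\pi_v$ commute. They generate an abelian algebra which contains the ranges of all $\Theta_W$. On its spectrum, $\pi_v$ and $\Theta_W$ are given by measurable maps $x_v$ and $A_W$. Almost surely, $x_v=A_Wv$ for all rational $W$ and all rational $v\in\PP(W)$.

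Fix distinct rational hyperplanes $W_1,W_2$. The set where $\im A_{W_1}=\im A_{W_2}$ defines a projection in $\M^{G\times S}=\C$. It is null, as $\pi_1\neq\pi_2$. The maps $A_{W_1}$ and $A_{W_2}$ agree on $\PP(Y)$. Hence they have a unique common extension $A\in G$.

Let $v$ be a rational point outside $\PP(W_1)\cup\PP(W_2)$. Choose two rational projective lines through $v$ which miss $\PP(Y)$. Each meets $\PP(W_1)$ and $\PP(W_2)$ in distinct points and lies in a rational hyperplane. So $x_v$ belongs to the image of each line under $A$. Thus $x_v=Av$ for every rational $v$.

Put $\Theta(F)=F(A)$. This is a sharp unital $G$-map on $G$. Since $h\circ\pi_v=\pi_{hv}$, we have $h(\Theta(F))=\Theta(F(\cdot\,h))$ for $h\in\SL_n(\mathbb Q)$. By continuity, this holds for all $h\in H$. \hfill$\blacksquare$

\section{Proofs of main results}

Throughout this section $n\geq3$, and we write $\widetilde G=\widetilde G_n$.

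\subsection{Proof of Theorem \ref{C}}
By Lemma \ref{state}, $\M$ is non-degenerate. By Corollary \ref{nondeg}(4), we may replace it by a tracial subsystem. Next, apply Corollary \ref{nondeg}(3) to the group $\{\Ad u\mid u\in\mathcal U(\M^{G\times H})\}$. After passing to its fixed point algebra, $\M^{G\times H}$ is central. At each stage $L^2(\M)$ is replaced by a subrepresentation, so it still has no $H$-fixed vectors.

Disintegrate $\M$, the actions and $\phi$ over $\M^{G\times H}$ \cite[Section X.3]{Ta03}. Almost every fiber $\M_z$ is a system with $\M_z^{G\times H}=\C$ and without $H$-fixed vectors in $L^2(\M_z)$. Lemma \ref{state} and Theorem \ref{ergodic} provide $\rho_z$ and $\Theta_z$.

Every non-trivial continuous homomorphism $H\to G$ is the standard one followed by some $\alpha\in\widetilde G$. Pushing $\Theta_z$ forward by $g\mapsto g\alpha$ gives a sharp unital $(G\times H)$-map on $\widetilde G$. Being such a map is a Borel condition on the values at a countable dense subset of $C_0(\widetilde G)$. By von Neumann's selection theorem, these maps can be chosen measurably in $z$. Their direct integral has a $G$-invariant measure class, so it extends normally to $L^\infty(\widetilde G)$. \hfill$\blacksquare$

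\subsection{A version of Theorem \ref{C} for lattices}

\begin{theorem}\label{lattice}
Let $\Gamma,\Sigma<\PSL_n(\R)$ be lattices with commuting trace preserving actions on a semifinite von Neumann algebra $(\N,\Tr)$. Assume that some $e\in\N_+$ satisfies $\Tr(e)<\infty$ and $\sum_{\gamma\in\Gamma}\gamma(e)=1$. Assume also that $L^2(\N)$ has no non-zero $\Sigma$-fixed vector.

Then there is a projection valued measure $\Theta$ on $\widetilde G$, with values in $\N$ and total mass $1$, such that
\begin{enumerate}
\item $\gamma(\Theta(O))=\Theta(\gamma O)$ and $\sigma(\Theta(O))=\Theta(O\sigma^{-1})$, for all $\gamma\in\Gamma$ and $\sigma\in\Sigma$,
\item $\Tr(\Theta(D))=\Tr(e)$, for every Borel fundamental domain $D$ of $\Gamma\backslash\widetilde G$, and
\item $\Theta$ commutes with every $\Sigma$-invariant abelian von Neumann subalgebra $\mathcal A\subset\N^\Gamma$.
\end{enumerate}
\end{theorem}

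{\it Proof.} For $x\geq0$ we have $\Tr(x)=\Tr(e\sum_\gamma\gamma(x))$. So the faithful normal functional $\Tr(e\,\cdot)$ on $\N^\Gamma$ does not depend on $e$, and is $\Sigma$-invariant.

Let $\widetilde\Sigma<H$ be the preimage of $\Sigma$ and put $\M=\Ind_{\Gamma\times\widetilde\Sigma}^{G\times H}\N$. The action of $G$ is integrable, being induced from an integrable action. The algebra $\M^G=\Ind_{\widetilde\Sigma}^H\N^\Gamma$ has an $H$-invariant faithful normal state. Thus $\M$ is a system. As a representation of $H$, the space $L^2(\M)$ is a multiple of $\Ind_{\widetilde\Sigma}^HL^2(\N)$. It has no fixed vectors, so $\M$ has no $H$-invariant normal state. Apply Theorem \ref{C} and evaluate at the identity, as in Section \ref{induced}. This gives $\Theta$ satisfying (1). Part (2) follows from the first formula of the proof.

To prove (3), note that $\widetilde G$ acts faithfully on $G/P$, the space of minimal parabolic subgroups. For $x\in G/P$, define a sharp unital $\Gamma$-map on $G/P$ by $\pi_x(f)=\Theta(\alpha\mapsto f(\alpha x))$. These maps generate the same algebra as $\Theta$. By the Markov--Kakutani theorem, applied to $\mathcal U(\mathcal A)$, some unital $\Gamma$-map $\Psi:C(G/P)\to\N$ commutes with $\mathcal A$. Then so does $\sigma\circ\Psi$, for every $\sigma\in\Sigma$. It suffices to approximate $\pi_x$ by such maps.

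Let $m_\Psi$ be the $\Gamma$-invariant measure on $\widetilde G\times G/P$ given by $m_\Psi(O\times O')=\Tr(\Theta(O)\Psi(O'))$. Let $\nu_\Psi$ be the image of its restriction to $D\times G/P$ under $(\alpha,z)\mapsto\alpha^{-1}z$. This finite measure does not depend on $D$. By (1), $\nu_{\sigma\circ\Psi}=\sigma_*\nu_\Psi$.

The action of the lattice $\Sigma$ on $G/P$ is minimal and strongly proximal \cite{Fur73}. So there are $\sigma_j\in\Sigma$ such that $\Psi_j=\sigma_j\circ\Psi$ satisfies $\nu_{\Psi_j}\to\Tr(e)\delta_x$. The first marginal of $m_{\Psi_j}$ does not depend on $j$. Together with the Kadison--Schwarz inequality, this gives
$$\|(\Psi_j(f)-\pi_x(f))\Theta(D)\|_2^2\leq\int_{D\times G/P}|f(z)-f(\alpha x)|^2\,dm_{\Psi_j}(\alpha,z)\to0.$$
This holds for all translates of $D$. Hence $\Psi_j(f)\to\pi_x(f)$ strongly. \hfill$\blacksquare$

\subsection{Proof of Theorem \ref{A}}
Suppose that $\Gamma<\SL_n(\R)$ contains $-1$. Then $\Gamma\curvearrowright X$ is stably orbit equivalent to the free action of $\Gamma/\{\pm1\}$ on $X/\{\pm1\}$. The conclusion is invariant under stable orbit equivalence, so we may assume that $\Gamma<\PSL_n(\R)$.

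Put $A=L^\infty(X)$ and let $B=L^\infty(Y)^{1/t}\subset M$. By \cite[Theorem A.1]{Po01}, these Cartan subalgebras are unitarily conjugate as soon as $B\prec_MA$. Assume by contradiction that $B\nprec_MA$. By \cite[Corollary 2.3]{Po03}, there are $b_j\in\mathcal U(B)$ with $\|E_A(xb_jy)\|_2\to0$, for all $x,y\in M$.

Amplify the comultiplication $bv_s\mapsto bv_s\otimes v_s$ of $L^\infty(Y)\rtimes\Lambda$, as in \cite[Section 5]{DHI16}. This gives a unital normal $*$-homomorphism
$$\Delta:M\to M\ot L(\Lambda)\subset M\ot M^t,\quad\text{with }\Delta(b)=b\otimes1\text{ for all }b\in B.$$
Write $M^t=q\mathbb M_k(M)q$, where $q$ is a diagonal projection with entries in $A$. Define
$$\mathcal Q=q\mathbb M_k(\langle M,e_A\rangle)q,\qquad\N=M\ot\mathcal Q,\qquad e=1\otimes qe_A.$$
Let $\Gamma$ act on $\langle M,e_A\rangle$, and hence on $\N$, by $\Ad(Ju_\gamma J)$. This action fixes $M\ot M^t$, and $\sum_\gamma\gamma(e)=1$. Let a second copy $\Sigma$ of $\Gamma$ act by $\Ad\Delta(u_\sigma)$.

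Since $\mathcal Q$ is of type I, the $L(\Lambda)$-bimodule $L^2(\mathcal Q)$ is weakly contained in the coarse bimodule. View $L^2(\N)$ as an $M$-bimodule through $\Delta$. By Fell absorption, it is weakly contained in a multiple of $L^2(M)\otimes_BL^2(M)$. As $B$ is abelian, it is then weakly contained in the coarse $M$-bimodule. Since $\Gamma$ is non-amenable, $L^2(\N)$ has no non-zero $\Sigma$-fixed vector.

Let $\Theta$ be given by Theorem \ref{lattice}. By part (3), it commutes with $\Delta(A)$. Cover $\widetilde G$ by countably many Borel sets $O$ whose left translates under $\Gamma$ are pairwise disjoint, and whose right translates are as well. For one of them, $f=\Theta(O)$ satisfies $\Tr(ef)>0$. By part (2), $\Tr(f)<\infty$. By part (1), $f\Delta(u_\sigma)f=0$ for all non-trivial $\sigma$. Therefore
$$f\Delta(x)f=\Delta(E_A(x))f,\quad\text{for all }x\in M.$$

Put $f_j=\Delta(b_j)f\Delta(b_j)^*$. For fixed $i$, we get
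$$\Tr(f_if_j)=\Tr\big(f\Delta(|E_A(b_i^*b_j)|^2)\big)\to0,\quad\text{as }j\to\infty.$$
Thus the bounded sequence $(f_j)$ tends weakly to $0$ in $L^2(\N)$. On the other hand, $\Delta(b_j)=b_j\otimes1$ commutes with $e$. So $\Tr(ef_j)=\Tr(ef)>0$ for all $j$, a contradiction. \hfill$\blacksquare$

\subsection{Proof of Corollary \ref{B}}
The first assertion follows from Theorem \ref{A} and \cite{Si55}. For the second, we use Furman's theorem \cite[Theorem A]{Fu99}. It concerns an ergodic pmp action of a lattice in a higher rank connected simple Lie group with finite center. If this action has no quotient given by translation on the adjoint group modulo a lattice, then every free ergodic pmp action stably orbit equivalent to it is virtually conjugate to it. \hfill$\blacksquare$

\subsection{Proof of Corollary \ref{D}}
Write $L(\Gamma)^t=p\mathbb M_l(L(\Gamma))p$ and put $\mathcal K=p(\C^l\otimes\ell^2(\Gamma))$. Let $\Gamma$ act on $\N=\mathbb B(\mathcal K)$ through right multiplication, and $\Sigma$ through $\theta$. Let $e$ be the compression to $\mathcal K$ of the projection onto $\C^l\otimes\delta_1$. Then $\sum_\gamma\gamma(e)=1$ and $\Tr(e)=t$. As $L(\Sigma)$ is diffuse, no non-zero Hilbert--Schmidt operator is $\Sigma$-fixed. So Theorem \ref{lattice} applies.

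The projection $\Theta(D)$ has rank $t$. Hence $t\in\mathbb N$, and the atoms of $\Theta$ form finitely many cosets $\Gamma\alpha_1,\dots,\Gamma\alpha_k$, which carry $\Theta$. These cosets are permuted by $\Sigma$. Let $\Sigma_0$ be the kernel of this permutation action. Then $\alpha_i(\Sigma_0)\subset\Gamma$.

Put $\mathcal K_i=\Theta(\{\alpha_i\})\mathcal K$. Then $\mathcal K=\bigoplus_i\mathcal K_i\otimes\ell^2(\Gamma)$ as a right module. For $\sigma\in\Sigma_0$, the operator $\theta(u_\sigma)$ maps $\mathcal K_i$ onto $\mathcal K_iu_{\alpha_i(\sigma)}$. This gives the stated formula.

If $t=1$, then $k=1$, $\Sigma_0=\Sigma$ and $\kappa_1$ is a character. If also $\Sigma=\Gamma$, then $\alpha_1(\Gamma)=\Gamma$, because $\alpha_1$ preserves covolume. So $\theta$ is onto. \hfill$\blacksquare$

\end{document}
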